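\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sch}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pten}{\widehat\otimes_\pi}
\DeclareMathOperator{\amp}{amp}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Choquet's theorem without the Radon--Nikod\'ym property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Edgar proved that, in a separable Banach space with the Radon--Nikod\'ym property, every point of a closed bounded convex set is the barycenter of a probability measure carried by the extreme points. We show that the converse is false. We construct a separable Banach space $X$ which contains a bounded $1$-tree and in which every closed bounded convex set has this representation property. Thus, under every equivalent norm, every vector of $X$ has an optimal integral representation by extreme points of the unit ball. In contrast, $X\pten Y$ contains a closed bounded convex set without extreme points whenever $Y$ is infinite dimensional.
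\end{abstract}

\maketitle

\section{Introduction}

Many norms are defined as an infimum over decompositions into elementary pieces, and one wants to know when an optimal decomposition exists. S.~Dantas, M.~Jung, \'O.~Rold\'an, and A.~Rueda Zoca \cite{DJRR} studied this question for series of elementary tensors. Later work replaced the series by integrals (see \cite{ADGJR,J}). Behind these questions lies a general one. Say that a separable Banach space has the \emph{integral representation property} if every point of every closed bounded convex subset $C$ is the barycenter of a probability measure carried by $\Ext(C)$. Which spaces have this property?

In 1975, G.~A.~Edgar \cite{E} showed that the Radon--Nikod\'ym property (RNP) is sufficient. There was good reason to expect it to be necessary. For norm-attaining operators the corresponding converse holds, by results of J.~Bourgain and R.~Huff \cite{B,H}. E.~Thomas \cite{Th} obtained a converse to Edgar's theorem by requiring representations in countable products. Moreover, the mere existence of extreme points, that is, the Krein--Milman property (KMP), implies the RNP for dual spaces \cite{HM}, Banach lattices \cite{BT}, spaces isomorphic to their squares \cite{S1}, and strongly regular spaces \cite{S2}. See \cite{AD1,LM,RW} for further results in this direction, and \cite{Al,Bo} for background.

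Our main result, Theorem \ref{main}, is that \emph{the integral representation property does not imply the RNP}. The space we build has in particular the KMP, but the theorem asks for considerably more than the existence of extreme points. The barycenter is prescribed and may lie in a very thin face, so one cannot replace it by a nearby generic point. For this reason, every step of our argument is a martingale step with an exact mean.

The paper is arranged as follows. Section \ref{back} collects the tools we quote. Section \ref{space} defines the space. Its norming functionals carry labels, which allow us to cut them down to subsets of the Cantor set even though multiplication by indicator functions is not available. In Section \ref{capacity}, we measure how much mass a point of a convex set can still move at distant levels, and we show that this capacity can be made finite. In Section \ref{fans}, we extract finite configurations, called fans, from martingales which do not converge. In Section \ref{mainsec}, we prove that a small martingale step destroys any given kind of fan, because a surviving fan would create additional capacity. The main theorem and its consequences for tensor products follow. We close with some questions.

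We borrow several ideas. Norming sets built on Schreier families come from S.~Argyros and I.~Deliyanni \cite{AD2}. The coding comes from B.~Maurey and H.~Rosenthal \cite{MR} and from W.~T.~Gowers and Maurey \cite{GM}. Coding of vectors appears in \cite{AM}, and dependent sequences annihilated by their functionals appear in \cite{AH}. The final $\ell_2$-sum is used as in \cite{DFJP}, and the transfinite martingale which ends the proof is Edgar's.

\section{Notation and Tools}\label{back}

\subsection{Basic notation}
All spaces are real. Let $\Delta=\{0,1\}^{\N}$, $\T_t=\{0,1\}^t$, and $\T=\bigcup_{t\geq0}\T_t$. A node $\beta\in\T_t$ has \emph{level} $|\beta|=t$ and determines a cylinder $[\beta]\subseteq\Delta$. For $T\subseteq\T_t$, put $[T]=\bigcup_{\beta\in T}[\beta]$. The Haar functions are $h_\beta=1_{[\beta0]}-1_{[\beta1]}$. A \emph{vector} is a real function on $\T$. Intervals are intervals of levels. Inequalities between functions on $\Delta$ are meant at every point.

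\subsection{Schreier families}
The family $\Sch_0$ consists of the subsets of $\N$ with at most one element. The family $\Sch_{k+1}$ consists of the unions of sets $F_1<\dots<F_q$ from $\Sch_k$ with $q\leq\min F_1$. We use the following standard facts (see \cite{AD2,AMT}).
\begin{itemize}
\item[(S1)] The families increase with $k$. They are stable under taking subsets and under moving elements to the right.
\item[(S2)] If $F_1<\dots<F_q$ belong to $\Sch_l$ and $\{\min F_p\}_p\in\Sch_k$, then $\bigcup_pF_p\in\Sch_{k+l}$.
\item[(S3)] Given $k\geq1$ and $\kappa>0$, every infinite subset of $\N$ contains a set from $\Sch_k$ carrying a probability which gives mass less than $\kappa$ to each set in $\Sch_{k-1}$.
\end{itemize}

\subsection{Measurable choices}\label{selection}
By the Jankov--von Neumann theorem, an analytic subset of a product of standard Borel spaces has a universally measurable selector. Also, if $\Sigma$ is analytic, then so is each set of probabilities $\{\mu:\mu(\Sigma)>r\}$ (see \cite[Chapter 7]{BS}).

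We shall associate with a point $y$ finite systems of points, functionals, and probabilities, subject to Borel conditions. The supremum of a Borel quantity over these systems is a universally measurable function of $y$. Suppose that, for each $y$, some system satisfies finitely many strict inequalities between Borel quantities and universally measurable functions of $y$. Then such a system can be chosen in a universally measurable way: insert rational numbers in the inequalities and apply the theorem. This justifies all the measurable choices below.

\section{Labelled functionals and the space $X$}\label{space}

A \emph{functional of width $n$} is a finitely supported real function $\ph$ on the pairs $(\beta,S)$ with $\beta\in S\subseteq\T_{|\beta|}$ and $|S|\leq n$. We call $S$ the \emph{label} and $|\beta|$ the level of the pair. A \emph{unit} is the indicator of a single pair. For a vector $x$, put
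\[
\ph(x)=\sum\ph(\beta,S)x(\beta),\qquad \widehat\ph=\sum\ph(\beta,S)h_\beta .
\]
We write $I\ph$ and $Ix$ for the restrictions to the levels in an interval $I$. A functional or a vector \emph{lives on} $I$ if it equals this restriction.

Let $\ph$ live on $[N,\infty)$. For $T\subseteq\T_N$, the \emph{component} $\ph_T$ is the restriction of $\ph$ to the pairs whose label has $T$ as its set of ancestors at level $N$. Note that $\widehat{\ph_T}$ vanishes off $[T]$. Define
\[
|\ph|_N=\sum_{T\subseteq\T_N}|\widehat{\ph_T}|\in C(\Delta).
\]
Then $|\ph|_{N'}\leq|\ph|_N$ for $N'\leq N$. The \emph{amplitude} of an arbitrary functional is
\[
\amp(\ph)=\sup_{N<N'}\ \max_\Delta\ \bigl|[N,N')\ph\bigr|_N .
\]
Restrictions to intervals do not increase it. If the $\ph_l$ live on successive intervals beginning at $t_l$, then
\begin{equation}\label{amp}
\amp(\ph_l)\leq A,\quad\sum_l|\ph_l|_{t_l}\leq B\quad\Longrightarrow\quad\amp\Bigl(\sum_l\ph_l\Bigr)\leq2A+B,
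\end{equation}
since an interval cuts at most two of the terms.

We use two \emph{operations of level $N$} on functionals living on $[N,\infty)$. A \emph{multiplier} sends $\ph$ to $\sum_Tc_T\ph_T$, where $|c_T|\leq1$. The \emph{enlargement} $\ph\mapsto\ph^{+T}$, for $T\subseteq\T_N$, is the linear map which adds to each label the nodes of $T$, extended by zeros to the appropriate level. Enlargement does not change the action on vectors. At each level $N'\geq N$, these operations only rescale or merge components. Hence they increase neither $|\ph|_N$ nor the amplitude.

Put $m_0=1$, $m_1=32$, $k_0=1$, $\ell_0=0$ and, for $j\geq1$,
\[
m_{j+1}=m_j^3,\qquad k_j=m_jk_{j-1}+1,\qquad w_j=j\Bigl(1+\sum_{i<j}\ell_i\Bigr),\qquad\ell_j=w_jm_j .
\]
A sum $\sum_p\ph_p$ is \emph{$k$-admissible} if its terms live on successive finite intervals whose initial points form a set in $\Sch_k$.

A \emph{history} is a finite sequence $(j,(t_1,V_1),\dots,(t_r,V_r))$, where $j$ is odd, $r\geq0$, $t_1<\dots<t_r$, and each $V_i$ is a finite set of finitely supported rational vectors. Fix an injection $\sigma$ from the histories into the even integers whose value exceeds $j$ and increases under extension. Write $\sigma_i$ for its value on $(j,(t_1,V_1),\dots,(t_{i-1},V_{i-1}))$.

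\begin{definition}\label{special}
A sum $\sum_{i\in F}\psi_i$ is \emph{$j$-special} if there is a history beginning with $j$, with $r>\max F$ and $\{t_i:i\in F\}\in\Sch_{k_j}$, such that the following hold for $i\in F$.
\begin{itemize}
\item[(a)] $\ell_{\sigma_i}\leq t_i$, and $\psi_i$ is a sum of at most $\ell_{\sigma_i}$ functionals of amplitude at most $1/m_{\sigma_i}$, living on successive subintervals of $[t_i,t_{i+1})$.
\item[(b)] If $\min F<i<\max F$, then $(\psi_i)_T(v)=0$ for all $T\subseteq\T_{t_i}$ and $v\in V_i$.
\end{itemize}
\end{definition}

Let $G_n$ be the smallest absolutely convex set of functionals of width $n$ which contains the units and obeys the following rules for $j\geq0$.
\begin{itemize}
\item[(R$_j$)] If $\amp(\ph)\leq1/m_j$ and $2\ph$ is a $k_j$-admissible sum of elements of $G_n$, which for odd $j$ is required to be $j$-special, then $\ph\in G_n$.
\end{itemize}
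A functional produced by (R$_j$) has \emph{index} $j$. The sets $G_n$ are $\sigma$-compact, increase with $n$, and consist of functionals of amplitude at most $1$. For even $j$, a $k_j$-admissible sum $\ph$ of elements of $RG_n$ satisfies
\begin{equation}\label{rule}
\ph\in\max\{2R,\,m_j\amp(\ph)\}\,G_n .
\end{equation}

\begin{lemma}\label{stable}
The set $G_n$ is stable under restrictions to intervals and under multipliers. Enlargement by $T$ maps it into $G_{n+|T|}$.
\end{lemma}

\begin{proof}
Consider restriction to $I$ followed by an operation of level $N\leq\min I$, and argue by induction on the construction of $G_n$. This map is linear, sends units to multiples of units, does not increase amplitudes, and preserves admissibility and condition (a). In a special sum, discard the indices $i$ for which $[t_i,t_{i+1})$ misses $I$. Each remaining index, except possibly the first and the last, has $[t_i,t_{i+1})\subseteq I$. Its components at level $t_i\geq N$ are rescaled or merged, so (b) is preserved.
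\end{proof}

Put $\|x\|_n=\sup_{\ph\in G_n}\ph(x)$. Let $X_n$ and $X$ be the completions of the finitely supported vectors under $\|\cdot\|_n$ and under
\[
\|x\|=\Bigl(\sum_{n\geq1}2^{-n}\|x\|_n^2\Bigr)^{1/2},
\]
respectively. The levels form a bimonotone finite dimensional decomposition of each of these spaces, so we regard their elements as vectors.

\begin{proposition}\label{tree}
The space $X$ contains a bounded $1$-tree, so it fails the RNP.
\end{proposition}

\begin{proof}
For a measure $\mu$ on $\Delta$, put $x_\mu(\beta)=\int h_\beta\,d\mu$. Since $|\widehat\ph|\leq1$ for $\ph\in G_n$, we have $\|x_\mu\|_n\leq\|\mu\|$. Let $x_\beta$ correspond to the uniform probability on $[\beta]$. Then $x_\beta\in B_X$ and $x_\beta=(x_{\beta0}+x_{\beta1})/2$. The difference $x_{\beta0}-x_\beta$ is the indicator of the node $\beta$, which has norm one.
\end{proof}

The next lemma provides all our upper estimates. Let $v_l$ be finitely many vectors living on successive intervals $J_l$ beginning at $t_l$, with $\|v_l\|_D\leq M$. Fix numbers $\theta_l\geq0$ and $L\geq1$. Call $\ph$ \emph{tame} if $|\ph(v_l)|\leq\theta_l$ for all but $L$ indices. For $a_l\geq0$, let $|a|_k$ be the largest sum $\sum_{l\in F}a_l$ with $\{t_l:l\in F\}\in\Sch_k$.

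\begin{lemma}\label{upper}
Let $v=\sum a_lv_l$ be a convex combination.
\begin{itemize}
\item[(a)] If $\ph\in G_D$ is a $k$-admissible sum of tame functionals, then
\[
|\ph(v)|\leq\sum a_l\theta_l+M(L+2)|a|_k.
\]
\item[(b)] If $j\geq1$ and every element of $G_D$ of index at least $j$ is tame, then
\[
\|v\|_D\leq\sum a_l\theta_l+2^{-m_j}M+M(L+2m_j)|a|_{k_j-1}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $s_1<\dots<s_q$ be the initial points of a $k$-admissible sum, and put $s_{q+1}=\infty$. Call $l$ \emph{cut} if $t_l<s_p\leq\max J_l$ for some $p$. By (S1), the $t_l$ of the cut indices other than the first form a set in $\Sch_k$. So the cut indices have weight at most $2|a|_k$. Every other $J_l$ precedes $s_1$ or lies in one interval $[s_p,s_{p+1})$.

(a). Each $[s_p,s_{p+1})$ contains at most $L$ intervals $J_l$ which are exceptional for the $p$th term. By (S1), these have total weight at most $L|a|_k$.

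(b). We prove by induction on $d$ that, for all $\ph\in G_D$ and all $a_l\geq0$,
\[
\Bigl|\ph\Bigl(\sum a_lv_l\Bigr)\Bigr|\leq\sum a_l(\theta_l+2^{-d}M)+M(L+2d)|a|_{dk_{j-1}} .
\]
This is clear for $d=0$. It holds for all $d$ when $\ph$ is tame, in particular for units, and it passes to absolutely convex combinations. A functional of index less than $j$ has the form $\frac12\sum\ph_p$, with a $k_{j-1}$-admissible sum of elements of $G_D$. The cut indices contribute at most $2M|a|_{k_{j-1}}$. Apply the case $d$ to $\ph_p$ and to the weights $a^p$ of the intervals contained in $[s_p,s_{p+1})$. By (S1) and (S2), $\sum_p|a^p|_{dk_{j-1}}\leq|a|_{(d+1)k_{j-1}}$, which gives the case $d+1$. Finally, take $d=m_j$.
\end{proof}

\section{Probes and capacities}\label{capacity}

From now on, $C\subseteq X$ is a nonempty closed bounded convex set, and $M_n=1+\sup_{x\in C}\|x\|_n$. Let $\tau$ be the topology generated by the norms $\|\cdot\|_n$. The set $C$ is $\tau$-complete. Indeed, a $\tau$-Cauchy sequence in $C$ converges weakly in the weighted $\ell_2$-sum of the spaces $X_n$, where $C$ is weakly closed. The coordinates generate the Borel sets of $C$, both for $\tau$ and for the norm.

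A \emph{random point} is a $C$-valued random variable. We freely extend probability spaces by independent variables. A \emph{dilation} of a random point $Y$ is a random point $Y'$ on such an extension whose conditional mean, given the original space, is $Y$. Thus successive dilations $Y_k$ form a martingale. If $\sum_k\E\|Y_{k+1}-Y_k\|_k<\infty$, this martingale $\tau$-converges almost surely to a dilation of every $Y_k$.

\begin{definition}
An \emph{$N$-probe} at $x\in C$ of \emph{class} $(n,R,A)$ is a random pair $(z,\ph)$ such that $z\in C$, the functional $\ph\in RG_n$ lives on $[N,\infty)$, and
\[
\E z=x,\qquad\amp(\ph)\leq A,\qquad|\ph|_N\leq1,\qquad\E|\ph|_N\leq1/N .
\]
Its \emph{value} is $\E\ph(z)$. It is \emph{tight} if $\E\|[0,N)(z-x)\|_N\leq1/N$. Let $c_N^{n,R}(x)$ be the supremum of the values of the $N$-probes at $x$ of class $(n,R,3)$. The \emph{capacities} of $x$ are
\[
c^{n,R}(x)=\inf_Nc_N^{n,R}(x),\qquad H_n(x)=\sup_Rc^{n,R}(x).
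\]
\end{definition}

The numbers $c_N^{n,R}(x)\in[0,RM_n]$ decrease with $N$ and increase with $R$. Finitely valued probes give the same supremum. To see this, replace $\ph$ by $0$ outside a large finite dimensional compact set, and take conditional expectations of $z$ and $\ph$ on a fine finite partition of the values of $\ph$. Hence the capacities are universally measurable.

Following a dilation by a nearly optimal probe gives a probe at the original point. Therefore \emph{each of $c_N^{n,R}$, $c^{n,R}$, and $H_n$ is a supermartingale along successive dilations}. We use this fact constantly.

\begin{lemma}\label{glue}
Let $(\ph_l,v_l)$ be independent finitely valued pairs, where the $\ph_l\in RG_n$ live on nonrandom successive intervals beginning at $t_l$, and $\|v_l\|_n\leq M$. Suppose that $|\ph_l|_{t_l}\leq1$ and $\E|\ph_l|_{t_l}\leq\kappa_l^2$, where $\sum\kappa_l\leq\kappa$. Then there are multipliers of level $t_l$, with coefficients in $[0,1]$ depending only on $\ph_1,\dots,\ph_{l-1}$, which turn $\ph_l$ into $\widetilde\ph_l$ with
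\[
\sum_l|\widetilde\ph_l|_{t_l}\leq1,\qquad\E|(\ph_l-\widetilde\ph_l)(v_l)|\leq(n+1)\kappa RM .
\]
\end{lemma}

\begin{proof}
Let $B_l=\{|\ph_l|_{t_l}>\kappa_l\}$. Delete the components $(\ph_l)_T$ for which $[T]$ meets $\bigcup_{i<l}B_i$, and divide by $1+\kappa$. At each point of $\Delta$, at most one surviving term exceeds its $\kappa_l$. This gives the first inequality.

The set $\bigcup_{i<l}B_i$ is a union of cylinders of level $t_l$, is independent of $(\ph_l,v_l)$, and contains a given point with probability at most $\kappa$. So a component is deleted with probability at most $n\kappa$. Since $\sum_T|(\ph_l)_T(v_l)|\leq RM$ by Lemma \ref{stable}, the second inequality follows.
\end{proof}

The next lemma turns a bound on capacity into tameness.

\begin{lemma}\label{tame}
If $c^{D,R}(x)<\Lambda$, there are $N$ and $L$ with the following property. For each finitely valued random point $Y$ with mean $x$, there is $\theta:C\to[0,\infty)$ with $\E\theta(Y)\leq\Lambda$ such that
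\[
|\ph(v_i)|\leq\theta(z_i)/R+\|z_i-x-v_i\|_D\quad\text{for all but $L$ indices $i$,}
\]
whenever $z_i\in C$, the $v_i$ live on successive finite intervals in $[N,\infty)$, and $\ph\in G_D$ has amplitude at most $1/R$.
\end{lemma}

\begin{proof}
Choose $\kappa>0$ and $N$ with $c_N^{D,R}(x)\leq\Lambda-2\kappa$ and $R\|[N,\infty)x\|_D\leq\kappa$. Let $K$ be the set of $\psi\in RG_D$ living on $[N,\infty)$ with $\amp(\psi)\leq1$. For random $\psi\in K$, the convex constraint $\E|\psi|_N\leq1/N$ implies $\E\psi(Y)\leq\Lambda-2\kappa$, and $\psi=0$ satisfies it strictly. By Hahn--Banach separation in $\mathbb R\times C(\Delta)$, there is a positive measure $\nu$ with
\[
\E\psi(Y)-\int\bigl(\E|\psi|_N-1/N\bigr)d\nu\leq\Lambda-2\kappa
\]
for every $K$-valued function $\psi$ of $Y$. Thus $\|\nu\|\leq N\Lambda$, and
\[
\theta(z)=2\kappa+\sup_{\psi\in K}\Bigl(\psi(z)-\int|\psi|_N\,d\nu\Bigr)
\]
satisfies $\E\theta(Y)\leq\Lambda$.

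Suppose that the required inequality fails for $2^r$ indices. Renumber them $1,\dots,2^r$, and let $t_i$ be the initial points of their intervals. Choose uniformly one of the sizes $2,4,\dots,2^r$, and then choose uniformly a dyadic block of indices of that size. Let $J^-$ and $J^+$ be its halves, and put $i=\max J^-$. Let $\psi$ be the average of $\pm R[t_a,t_b)\ph$ over $a\in J^-$ and $b\in J^+$, with the sign of $\ph(v_i)$.

Then $\psi\in K$ and $\psi(v_i)=R|\ph(v_i)|$. So $\psi(z_i)>\theta(z_i)-\kappa$, which forces $\int|\psi|_N\,d\nu>\kappa$. On the other hand, for fixed $T$ and $\gamma\in\Delta$, the number $\widehat{\psi_T}(\gamma)$ is, up to sign, the difference of the means over $J^+$ and $J^-$ of a fixed sequence bounded by $1$. Orthogonality of dyadic martingale differences gives $\E|\widehat{\psi_T}(\gamma)|^2\leq4/r$. Hence $\kappa\leq N\Lambda2^{2^N+1}r^{-1/2}$, which bounds $r$ independently of $Y$.
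\end{proof}

Call $j\geq1$ \emph{$D$-large} if $8M_Dm_j^3\leq2^{m_j}$. With $D$ understood, let $p_j(v)$ be the supremum of $|\ph(v)|$ over those $\ph\in G_D$ which are $(k_j-1)$-admissible sums of functionals of amplitude at most $1/m_{j+1}$.

\begin{lemma}\label{compress}
Let $j$ be even and $D$-large. For all $x\in C$, $n$, and $N$, there is a finitely valued tight $N$-probe $(z,\ph)$ at $x$ of class $(n,15m_j,15)$, with value greater than $c^{n,m_j}(x)-1/N$, such that
\[
\E\|z-x\|_D<\frac{c^{D,m_j}(x)+2}{m_j},\qquad\E p_j(z-x)<\frac{c^{D,m_{j+1}}(x)+2}{m_{j+1}} .
\]
\end{lemma}

\begin{proof}
We first explain how to average probes. Choose recursively independent finitely valued $t_l$-probes $(z_l,\ph_l)$ at $x$ of class $(n,R,A)$. Take $t_l$ so large that the earlier functionals live below $t_l$, and that $x$ and all values of the earlier $z_i$ have negligible tails beyond $t_l$. Apply Lemma \ref{glue} with $v_l=z_l$.

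Let $a$ be a probability vector with $\{t_l:a_l>0\}\in\Sch_{k_e}$, where $e$ is even. If $t_1$ is large and the $t_l$ grow fast, then \eqref{amp} and \eqref{rule} show that $(\sum a_lz_l,\sum_{a_l>0}\widetilde\ph_l)$ is an $N$-probe of class
\[
\bigl(n,\ \max\{2R,(2A+1)m_e\},\ 2A+1\bigr).
\]
Its value is as close as we wish to $\sum a_l\E\ph_l(z_l)$, uniformly in $a$. Indeed, $\widetilde\ph_l(z_i)$ is negligible for $i<l$, while independence gives $\E\widetilde\ph_l(z_i)=\E\widetilde\ph_l(x)$ for $i>l$.

Start with nearly optimal probes of class $(n,m_j,3)$, and take $e=0$ and $q$ equal weights, with $t_1\geq q$. Each coordinate of the average has variance at most $M_1^2/q$. Taking $q$ large, we obtain, for every $N$, tight $N$-probes of class $(n,2m_j,7)$ with values arbitrarily close to, or above, $c^{n,m_j}(x)$.

Now average these tight probes, with $e=j$. The vectors $v_l=[t_l,t_{l+1})(z_l-x)$ satisfy $\|v_l\|_D\leq2M_D$, and we may arrange that $\E\|z_l-x-v_l\|_D\leq2/t_l$. Use Lemma \ref{tame} for $R=m_j$ and for $R=m_{j+1}$, with $\Lambda=c^{D,R}(x)+1$. Take for $Y$ the point $z_l$, where $l$ is chosen independently with law $a$. The numbers $N,L$ of that lemma do not depend on $a$. So we may take $t_1$ beyond both values of $N$, and use (S3) to make $|a|_{k_j-1}$ negligible.

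Functionals of index at least $j$ have amplitude at most $1/m_j$. The two estimates now follow by taking expectations in parts (b) and (a) of Lemma \ref{upper}, respectively.
\end{proof}

Probes can also be applied one after another. Fix $q\geq30$ and $N$, and start from a random point $Y_0$. For $g=1,\dots,q$, sample $(Y_g,\ph_g)$ from a measurably chosen probe at $Y_{g-1}$ given by Lemma \ref{compress}. Take its parameter to be at least $qN$ and above all the levels used before. We call $(Y_q,\frac1q\sum\ph_g)$ a \emph{chain}. By \eqref{amp} and \eqref{rule}, conditionally on $Y_0$ it is a tight $N$-probe of class $(n,\max\{30m_j/q,2\},2)$. Since $\E\ph_g(Y_q)=\E\ph_g(Y_g)$, its value is at least
\begin{equation}\label{chain}
\frac1q\sum_{g<q}\E c^{n,m_j}(Y_g)-\frac1N .
\end{equation}

\begin{proposition}\label{finite}
Every random point has a dilation $Z$ with $\E H_n(Z)<\infty$ for all $n$.
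\end{proposition}

\begin{proof}
Let $Y$, $D$, $R\geq2$, and $0<\kappa\leq1$ be given. Let $j$ be even and $D$-large, with $m_j\geq R$. We claim that $Y$ has a dilation $Y'$ such that
\begin{gather*}
\E c^{n,m_j}(Y')\leq\E c^{n,R}(Y)+\kappa\qquad(n\leq D+1),\\
\E\|Y'-Y\|_D\leq31(D+1)\bigl(\E c^{D,R}(Y)+3\bigr)/R .
\end{gather*}
Run a chain of width $n$ and length $q=\lceil30m_j/R\rceil$. It has class $(n,R,2)$, so its value is at most $\E c_N^{n,R}(Y_0)$. For large $N$, \eqref{chain} gives
\[
\E c^{n,m_j}(Y_q)\leq\frac1q\sum_{g<q}\E c^{n,m_j}(Y_g)\leq\E c^{n,R}(Y_0)+\kappa .
\]
Do this first for $n=D$, and then in turn for the other $n\leq D+1$. Along each of these chains, the average of $\E c^{D,m_j}(Y_g)$ is at most $\E c^{D,R}(Y)+1$. The norm estimate in Lemma \ref{compress} proves the claim.

Let $Z_1$ be the given point, $R_1=2$, and $\Lambda_1=2M_1+1$. Suppose that $\E c^{n,R_D}(Z_D)\leq\Lambda_n-2^{-D}$ for $n\leq D$. Put $\Lambda_{D+1}=R_DM_{D+1}+1$. Apply the claim with $R=R_D$, $\kappa=2^{-D-1}$, and $R_{D+1}=m_j$ so large that
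\[
31(D+2)(\Lambda_{D+1}+3)/R_{D+1}\leq2^{-D}.
\]
This gives $Z_{D+1}$ and continues the induction. The martingale $(Z_D)$ converges to a dilation $Z$ with $\E c^{n,R}(Z)\leq\Lambda_n$ for all $n$ and $R$. Let $R\to\infty$.
\end{proof}

\section{Martingales which do not converge}\label{fans}

Call $x\in C$ \emph{divergent} if some $C$-valued martingale starting at $x$ fails to $\tau$-converge with positive probability. We shall cover the divergent points by countably many analytic sets.

\begin{definition}
An \emph{$\eps$-frame} is a finite family $(\mu_\alpha,A_\alpha)$ of positive rationals with sum $1$ and clopen subsets of $\Delta$, such that $\sum\mu_\alpha1_{A_\alpha}\leq\eps$. Fix $n$, $\delta>0$, an $\eps$-frame, and $N_0$. An \emph{$N$-fan} at $x$ is a finitely valued random triple $(\alpha,z,\ph)$ such that:
\begin{itemize}
\item[(F1)] $(z,\ph)$ is an $N$-probe at $x$ of class $(n,1,1)$ and value at least $\delta$;
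\item[(F2)] $\alpha$ has law $(\mu_\alpha)$, and $|\ph|_N\leq\eps$ off $A_\alpha$;
\item[(F3)] $\|[N_0,\infty)\E(z\mid\alpha)\|_{2n}\leq\delta/4800$.
\end{itemize}
The \emph{fan set} $\Sigma$ of these data is the analytic set of points which have an $N$-fan for every $N$.
\end{definition}

\begin{proposition}\label{cover}
If $x$ is divergent, there are $n$ and a rational $\delta>0$ such that, for every $\eps>0$, the point $x$ lies in the fan set of $n$, $\delta$, some $\eps$-frame, and some $N_0$.
\end{proposition}

\begin{proof}
Let $(f_k)$ be a martingale witnessing divergence, with filtration $(\mathcal F_k)$ and coordinatewise limit $\zeta$. For every event $B$ of positive probability, even on an extension, we have $\E(\zeta\mid B)\in C$. Indeed, with $g_k=\PP(B\mid\mathcal F_k)$, the vectors $\E(g_kf_k)\in\PP(B)C$ form a Cauchy sequence in $X$, because $(g_k)$ converges in $L_1$. Their limit is $\E(1_B\zeta)$.

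Put $d_n(v)=\lim_N\|[N,\infty)v\|_n$. If $d_n(\zeta)=0$ almost surely, then $f_k\to\zeta$ almost surely in $X_n$. So there are $n$ and $\eta>0$ for which $\Omega_0=\{d_n(\zeta)>2\eta\}$ has probability $p>0$.

For each fixed $v$, the event $\Omega_0\cap\{d_n(\zeta-v)\leq\eta\}$ is null. Otherwise, averaging over a subevent on which the tail norms converge uniformly gives $d_n(v)\leq\eta$. Then $d_n(\zeta)\leq2\eta$ on that event, which is impossible.

\smallskip
\emph{Step 1: functionals which are small in mean.} Fix $N$, $\kappa>0$, and a probability $\nu$ on $\Delta$. Let $G$ be the set of elements of $G_n$ living on $[N,\infty)$. The linear map $Q\ph=(\widehat{\ph_T})_T$ sends $G$ into the unit ball of the separable Hilbert space $\bigoplus_TL_2(\nu)$.

Suppose that a vector $v$ satisfies $|\ph(v)|\leq\eta/4$ whenever $\ph\in G$ and $\|Q\ph\|\leq\kappa$. By the Hahn--Banach theorem, there is $u_v$ in that Hilbert space with $|\ph(v)-\langle Q\ph,u_v\rangle|\leq\eta/4$ for all $\ph\in G$. If $\|u_v-u_{v'}\|\leq\eta/2$, then $d_n(v-v')\leq\eta$. So these vectors are covered by countably many sets of $d_n$-diameter at most $\eta$. Almost surely on $\Omega_0$, the vector $\zeta$ is therefore not one of them.

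Now fix $\kappa'>0$. Consider the finitely valued random $\ph\in G$ such that $\ph(\zeta)>\eta/4$ on $\Omega_0$, outside an event of probability at most $\kappa'$. Their functions $\E|\ph|_N$ form a convex subset of $C(\Delta)$, by independent mixing. Choosing from a countable dense subset of $G$ in the preceding paragraph, we see that $\inf\int\E|\ph|_N\,d\nu=0$ for every $\nu$. By separation, $\E|\ph|_N$ can be made uniformly as small as we wish.

Thus, with $\kappa_i=2^{-i}\eps$, there are finitely valued $\ph_i\in G_n$, living on nonrandom intervals $[t_i,t_{i+1})$, such that $\E|\ph_i|_{t_i}\leq\kappa_i^2$. We may also require that $\ph_i(\zeta)>\eta/4$ for all $i$ on an event $\Omega_1$ of probability at least $p/2$.

\smallskip
\emph{Step 2: localization.} Put $B_i=\{|\ph_i|_{t_i}>\kappa_i\}$, and fix an outcome in $\Omega_1$. Let $\lambda_\beta$ be the uniform probability on $[\beta]$. The measures
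\[
\nu_i=\sum_{T\subseteq\T_{t_i}}|(\ph_i)_T(\zeta)|\sum_{\beta\in T}\lambda_\beta
\]
have mass at most $nM_n$. Let $\nu$ be the weak$^*$ limit of a subsequence. Choose $k$ such that $A=B_1\cup\dots\cup B_k$ satisfies $\nu(\bigcup_iB_i\setminus A)<\eta/8$.

Fix $q\geq2/\eps$. There are arbitrarily large $i_1<\dots<i_q$ such that each clopen set $O_s=\bigcup_{r<s}B_{i_r}\setminus A$ has $\nu_{i_s}(O_s)<\eta/8$. Delete from $\ph_{i_s}$ the components for which $[T]$ meets $O_s$, and average the $q$ results. We obtain $\ph\in G_n$ such that, for $N\leq t_{i_1}$,
\begin{equation}\label{local}
\ph(\zeta)>\eta/8,\qquad|\ph|_N\leq\eps\ \text{ off }A,\qquad|\ph|_N\leq\sum_{i\geq i_1}|\ph_i|_{t_i}.
\end{equation}
For the middle inequality, note that at a point off $A$ at most one of the $q$ terms exceeds $\eps/2$. Taking the least $k$ for which such tuples exist arbitrarily far out makes $A$ measurable. Each point of $\Delta$ lies in $A$ with probability at most $\sum\kappa_i=\eps$.

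\smallskip
\emph{Step 3: the fans.} We may assume that the probability space is atomless. Choose finitely many disjoint subevents of $\Omega_1$ on which $A$ is constant, with rational probabilities whose sum is at least $p/4$. On the remaining event put $A=\emptyset$ and $\ph=0$. This defines an $\eps$-frame and a random index $\alpha$. Take a rational $0<\delta<p\eta/32$. Since $\E(\zeta\mid\alpha)\in X$, we can choose $N_0$ so that (F3) holds for $\zeta$.

Given $N$, use in \eqref{local} the first suitable tuple beyond a large nonrandom index. Keep finitely many values of $\ph$, covering nearly all the probability, and replace the others by $0$. With $z=\E(\zeta\mid\alpha,\ph)$, the triple $(\alpha,z,\ph)$ is an $N$-fan at $x$.
\end{proof}

\section{The converse of Edgar's theorem is false}\label{mainsec}

\begin{theorem}\label{main}
The separable Banach space $X$ fails the Radon--Nikod\'ym property and has the integral representation property. More precisely, if $C\subseteq X$ is closed, bounded, and convex, then every $C$-valued random variable has a dilation which lies almost surely in $\Ext(C)$.
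\end{theorem}

The main work is to escape from a fan set by a small dilation. Fix $n$, $D\geq n$, $R$, and an $\eps$-frame. Fix also an odd $D$-large $j$ with $m:=m_j\geq R$. Until the end of Proposition \ref{escape}, all functionals live beyond a level at which every $A_\alpha$ is a union of cylinders. Let $\ph^\alpha$ be the restriction of $\ph$ to the pairs whose label $S$ satisfies $[S]\cap A_\alpha\neq\emptyset$. This restriction is a multiplier. Call a set $\Gamma$ of indices \emph{good} if $\sum_{\alpha\notin\Gamma}\mu_\alpha\leq n\sqrt\eps$.

Let $H_D(y)<\infty$. For even $\sigma>j$, the \emph{$(\sigma,N)$-path} from $y$ is the chain $(z,\ph)$ of length $q=m_\sigma/m$ obtained from Lemma \ref{compress} with index $\sigma$. It is a finitely valued tight $N$-probe of class $(n,30m,2)$. Its functional is a sum of $q$ successive terms of amplitude at most $15m/m_\sigma$. Its intermediate points $Y_g$ and its endpoint $z$ satisfy
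\begin{equation}\label{path}
\E\|Y_g-y\|_D\leq\frac{H_D(y)+2}m,\qquad\E p_\sigma(z-y)\leq\frac{H_D(y)+2}{m_\sigma}.
\end{equation}
Define
\[
h(y)=\inf_{\sigma,N}\ \frac1q\sum_{g<q}\E c^{n,R}(Y_g)\in[0,RM_n].
\]
The infimum is countable, so $h$ is universally measurable. By \eqref{chain}, every $(\sigma,N)$-path has value at least $h(y)-1/N$.

\begin{lemma}\label{mark}
Let $H_D(y)<\infty$ and let $N$ be given. There are a nonrandom good set $\Gamma$, a finitely valued random point $z$, and finitely valued random functionals $\Psi$, $\Theta_\alpha$, $\Xi_\alpha$ $(\alpha\in\Gamma)$ living on $[N,\infty)$, with the following properties.
\begin{itemize}
\item[(a)] $\E z=y$, \ $\E\|z-y\|_D<(H_D(y)+2)/m^3$, \ and \ $\E\Psi(z)>h(y)-1/N$.
\item[(b)] $\Psi$ and the $\Xi_\alpha$ belong to $11m_{j+1}G_n$ and have amplitude at most $11$. The maximum of $|\Psi|_N$ and the $|\Xi_\alpha|_N$ is at most $1$ and has mean at most $1/N$.
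\item[(c)] $\Theta_\alpha\in240mG_{2n}$ and $\amp(\Theta_\alpha)\leq22$. As functionals on vectors,
\[
\Psi^\alpha=\Theta_\alpha+2\sqrt\eps\,\Xi_\alpha.
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $h(y)=0$, take $z=y$ and zero functionals. Assume that $h(y)>0$.

\smallskip
\emph{Step 1: preparing the paths.} Let $(z,\ph)$ be a $(\sigma,N')$-path with $N'\geq D$. Choose an interval $[N',N'')$ carrying $\ph$, and a rational vector $u=u(z)$ living on it, with $\|u\|_D\leq3M_D$ and $\E\|z-y-u\|_D\leq2/N'$. Change the signs of the components of $\ph$ so that $\ph_T(u)\geq0$ for all $T\subseteq\T_{N'}$. Along a subsequence of values of $N'$,
\[
\E\ph(u)\to b(\sigma)\geq h(y),\qquad\E\ph^\alpha(u)\to b_\alpha(\sigma).
\]
We only use paths from these subsequences. Labels have at most $n$ nodes, so $\sum\mu_\alpha b_\alpha(\sigma)\leq n\eps b(\sigma)$. Hence $\Gamma(\sigma)=\{\alpha:b_\alpha(\sigma)\leq\sqrt\eps\,b(\sigma)\}$ is good.

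Color each history $\mathbf h$ beginning with $j$ by $\Gamma(\sigma(\mathbf h))$. There are a history $\mathbf h_0$ and a color $\Gamma$ such that every extension of $\mathbf h_0$ has a further extension of color $\Gamma$. Otherwise, successive extensions would exclude all of the finitely many colors.

\smallskip
\emph{Step 2: sampling.} Starting from $\mathbf h_0$, we build a random history in stages. At stage $l$, only finitely many histories are possible. Extend each one to a history of color $\Gamma$, and call its code $\sigma(l)$. Choose a nonrandom $t_l$ beyond all the levels used so far and beyond every possible $\ell_{\sigma(l)}$.

Conditionally on the past, sample $r_lw_{\sigma(l)}$ independent paths of index $\sigma(l)$ from $y$, on successive intervals beyond $t_l$. Here $r_l$ is a large integer. Apply Lemma \ref{glue} to their pairs $(\ph,u)$, and divide the paths into $r_l$ consecutive groups of size $w_{\sigma(l)}$. For each group, form the sum $\psi$ of its modified functionals and the average $v$ of its vectors $u$. By \eqref{amp} and \eqref{rule}, $\psi\in60mG_n$ and $\amp(\psi)\leq5$. Let $V_l$ be the set of these $r_l$ vectors. Append $(t_l,V_l)$ to the history, followed by a pair $(t,\emptyset)$ with $t$ beyond all the levels just used.

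After all the sampling, select one group at each stage, uniformly and independently. Denote its data by $\psi_l$, $v_l$, $z_{l,s}$, $u_{l,s}$. The history does not record these selections. So, conditionally on all the samples, the pairs $(\psi_l,v_l)$ are independent and $\E|\psi_l|_{t_l}\leq1/r_l$. Apply Lemma \ref{glue} once more, conditionally on the samples, and keep the notation $\psi_l$. Now $\sum_l|\psi_l|_{t_l}\leq1$, and $(\psi_l)_T(v_l)\geq0$ for $T\subseteq\T_{t_l}$.

Take a nonrandom probability vector $a$ with $\{t_l:a_l>0\}\in\Sch_{k_j}$. Below, $o(1)$ denotes an error which can be made arbitrarily small by the following choices, in this order. First, take $t_l$, $r_l$, and the path parameters large and rapidly increasing. Then, by (S3), take $a$ supported on large $l$, with $|a|_{k_j-1}$ small.

The variables $\ph(u)$ and $\ph^\alpha(u)$ are bounded by $90mM_D$, and $w_{\sigma(l)}\geq\sigma(l)\geq l$. By Chebyshev's inequality and the two applications of Lemma \ref{glue}, for each $l$ in the support of $a$ we have, with probability $1-o(1)$,
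\[
\psi_l(v_l)\geq b(\sigma(l))-o(1)>0,\qquad0\leq\psi_l^\alpha(v_l)\leq2\sqrt\eps\,\psi_l(v_l)\quad(\alpha\in\Gamma).
\]
Replace $\psi_l$ by $0$ when this fails, and also when $a_l=0$. Put
\[
z=\sum_l\frac{a_l}{w_{\sigma(l)}}\sum_sz_{l,s},\qquad\Psi=\sum_l\psi_l,\qquad\Xi_\alpha=\frac1{2\sqrt\eps}\sum_{\psi_l\neq0}\frac{\psi_l^\alpha(v_l)}{\psi_l(v_l)}\,\psi_l .
\]
Property (b) follows from \eqref{amp} and from \eqref{rule} with index $j+1$. Each path has conditional mean $y$, so $\E z=y$ exactly. Moreover, $\E\|z-y-\sum a_lv_l\|_D=o(1)$ and $\Psi(y)=o(1)$. Hence $\E\Psi(z)\geq h(y)-o(1)$.

\smallskip
\emph{Step 3: the special functionals.} For $\psi_l\neq0$, the numbers $\lambda_T=(\psi_l)_T(v_l)/\psi_l(v_l)$, $T\subseteq\T_{t_l}$, form a probability vector. Let $e(T)=1$ if $[T]$ meets $A_\alpha$, and $e(T)=0$ otherwise. Define
\[
\omega_l=\sum_T\lambda_T\bigl((\psi_l^\alpha)^{+T}-e(T)\psi_l^{+T}\bigr),\qquad\Theta_\alpha=\sum_l\omega_l .
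\]
The identity in (c) is immediate. For $U\subseteq\T_{t_l}$, antisymmetry gives
\[
(\omega_l)_U(v_l)=\psi_l(v_l)\sum_{T\cup T'=U}\lambda_T\lambda_{T'}\bigl(e(T')-e(T)\bigr)=0 .
\]
These components also vanish on the other vectors of $V_l$, which live on other intervals.

We have $\omega_l\in120mG_{2n}$, $\amp(\omega_l)\leq10$, and $|\omega_l|_{t_l}\leq2|\psi_l|_{t_l}$. Also, $\omega_l$ is a sum of at most $\ell_{\sigma(l)}$ successive terms of amplitude at most $30m/m_{\sigma(l)}$. So $\amp(\Theta_\alpha)\leq22$, and $\sum_l\omega_l/(120m)$ is a $j$-special sum of elements of $G_{2n}$. Rule (R$_j$) gives (c).

\smallskip
\emph{Step 4: the norm of the step.} Apply Lemma \ref{tame} at $y$, with $m_{j+1}$ in place of $R$ and with $\Lambda=H_D(y)+1$. Use the random point $z_{l,s}$, where $l$ has law $a$ and $s$ is uniform. The two constants of that lemma can be fixed before all the choices above. Put
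\[
\theta_l=\frac1{w_{\sigma(l)}}\sum_s\Bigl(\frac{\theta(z_{l,s})}{m_{j+1}}+\|z_{l,s}-y-u_{l,s}\|_D\Bigr)+\frac{3M_D(L+2)}{\sigma(l)}+p_{\sigma(l)}(v_l).
\]
We claim that every $\chi\in G_D$ of index at least $j$ satisfies $|\chi(v_l)|\leq\theta_l$ for all but two values of $l$.

First, let $\chi'\in G_D$ be a sum of at most $w_{\sigma(l)}/\sigma(l)$ successive terms of amplitude at most $1/m_{j+1}$. Each term cuts at most two path intervals and has at most $L$ exceptional paths. So $|\chi'(v_l)|$ is bounded by the first two summands of $\theta_l$. This settles the functionals of index greater than $j$.

If $\chi$ has index $j$, split its special sum into three parts, according to whether the code of a term is smaller than, larger than, or equal to $\sigma(l)$. Each part is a restriction of $\chi$ to an interval.
\begin{itemize}
\item The first part has the form $\chi'$ above, by the definition of $w_{\sigma(l)}$.
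\item The second part is a $(k_j+1)$-admissible sum of terms of amplitude at most $1/m_{\sigma(l)+1}$. Since $k_j+1<k_{\sigma(l)}$, it contributes at most $p_{\sigma(l)}(v_l)$.
\item For the third part, consider the last term of $\chi$ whose code is one of the $\sigma(l)$. By injectivity, its history agrees with ours before that term. By Definition \ref{special}(b), each earlier term with code $\sigma(l)$ vanishes on $v_l$, unless it is the first term of $\chi$.
\end{itemize}
This proves the claim. By \eqref{path}, $\E\sum a_l\theta_l\leq(H_D(y)+1)/m^3+o(1)$. Lemma \ref{upper}(b) now gives
\[
\E\|z-y\|_D\leq(H_D(y)+1)/m^3+3M_D2^{-m}+o(1).
\]
Since $j$ is $D$-large, (a) follows.
\end{proof}

For a fan set $\Sigma$, let $s(y)$ be the supremum of $\PP(Y\in\Sigma)$ over the random points $Y$ with mean $y$. By Subsection \ref{selection}, $s$ is universally measurable and is a supermartingale along successive dilations. Given $n$, $\delta$, and $\Lambda$, fix $\eps=\eps(n,\delta,\Lambda)\in(0,1)$ with
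\begin{equation}\label{eps}
\sqrt\eps\,(3\Lambda+nM_n)\leq\delta/10 .
\end{equation}

\begin{proposition}\label{escape}
Let $\Sigma$ be the fan set of $n$, $\delta$, an $\eps(n,\delta,\Lambda)$-frame, and $N_0$. Let $Z$ be a random point with $H_n(Z)\leq\Lambda$ and $\E H_d(Z)<\infty$ for all $d$. Then, for all $D$ and $\rho>0$, there is a dilation $Y$ of $Z$ with $\E\|Y-Z\|_D<\rho$ and $\E s(Y)\leq1/2$.
\end{proposition}

\begin{proof}
Let $\mathcal U$ be the class of dilations $Y$ of $Z$ with $\E\|Y-Z\|_D<\rho$. Suppose that $\E s(Y)>1/2$ throughout $\mathcal U$. Put $\kappa=\delta/20$ and $H_*=\inf_{Y\in\mathcal U}\E H_n(Y)$.

\smallskip
\emph{Step 1: stabilizing the capacity.} There are $Y_0\in\mathcal U$ with $\E H_n(Y_0)\leq H_*+\kappa$, and numbers $R$, $D'\geq\max\{D,n\}$, and $\rho'>0$, such that every dilation $Y$ of $Y_0$ with $\E\|Y-Y_0\|_{D'}<\rho'$ belongs to $\mathcal U$ and satisfies
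\begin{equation}\label{persist}
\E c^{n,R}(Y)\geq H_*-\kappa .
\end{equation}
Otherwise, starting from a near minimizer, we find successive dilations $Z_k$ with $\E c^{n,k}(Z_k)<H_*-\kappa$, so close together that they converge to some $Z_\infty\in\mathcal U$. Then $\E H_n(Z_\infty)\leq H_*-\kappa$, a contradiction.

Rename $D'$ as $D$, and let $b$ be the number of indices in the frame. Choose an odd $D$-large $j$ such that $m=m_j\geq R$ and
\[
(\E H_D(Y_0)+2)/m<\rho'/2,\qquad2^bRM_n/m\leq\delta/10 .
\]
If $Y$ is a dilation of $Y_0$ with $\E\|Y-Y_0\|_D<\rho'/2$, then
\begin{equation}\label{h}
\E h(Y)\geq H_*-\kappa .
\end{equation}
To see this, choose measurably a nearly minimizing path in the definition of $h(Y)$, stop it at a uniform time $g<q$, and use \eqref{path} and \eqref{persist}.

\smallskip
\emph{Step 2: repeating the step.} Let $N\geq\max\{m^2,N_0\}$ be large. Apply Lemma \ref{mark} successively $m^2$ times, starting from $Y_0$. Each time, take the parameter at least $2N$ and above all the levels used before. We obtain a martingale $(Y_g)$ and data $\Gamma_g$, $\Psi_g$, $\Theta_{\alpha,g}$, $\Xi_{\alpha,g}$, where $\Gamma_g$ is known before step $g$ is sampled. By Lemma \ref{mark}(a), $\E\|Y_g-Y_0\|_D<\rho'/2$ for all $g$. Put $Y=Y_{m^2}$.

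Call $g$ \emph{late} if the set $\Gamma_g$ has already occurred $m$ times. At most $2^bm$ indices are not late. Choose an independent uniform index $g_*$, and put $\Gamma=\Gamma_{g_*}$ and $J=\{g:\Gamma_g=\Gamma\}$. Define
\[
\Psi=\frac1{|J|}\sum_{g\in J,\ g\text{ late}}\Psi_g ,
\]
and define $\Theta_\alpha$ and $\Xi_\alpha$ for $\alpha\in\Gamma$ in the same way. These sums vanish unless $|J|>m$. By \eqref{amp} and by \eqref{rule} with index $0$, the functionals $\Psi$ and $\Xi_\alpha$ lie in $m_{j+1}G_n$ and have amplitude at most $2$, while
\begin{equation}\label{480}
\Theta_\alpha\in480\,G_{2n}.
\end{equation}
The constant in \eqref{480} does not depend on $j$, which is the purpose of the construction.

The mean of $\Psi$ over $g_*$ is $m^{-2}\sum_{g\text{ late}}\Psi_g$. In the same way, the maximum of $|\Psi|_N$ and the $|\Xi_\alpha|_N$ is at most $1$ and has conditional mean at most $1/(2N)$, given $Y_0$. Lateness is known before each step. So the martingale property, \eqref{h}, and $0\leq h\leq RM_n$ give
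\begin{equation}\label{value}
\E\Psi(Y)\geq H_*-\kappa-\delta/10-1/N .
\end{equation}

\smallskip
\emph{Step 3: a surviving fan creates capacity.} Since $Y\in\mathcal U$, it has a dilation $Y'$ with $\PP(Y'\in\Sigma)>1/2$. On this event, sample a fan $(\alpha,z,\ph)$ at $Y'$, with parameter at least $2N$ and beyond all the previous levels. Elsewhere put $z=Y'$. Let $O$ be the event that $Y'\in\Sigma$ and $\alpha\in\Gamma$, and define
\[
\chi=\Psi+1_O(\ph-\Psi^\alpha).
\]
On $O$, the function $|\Psi-\Psi^\alpha|_N$ vanishes on $A_\alpha$, and $|\ph|_N\leq\eps$ off $A_\alpha$. Hence $|\chi|_N\leq1+\eps$. It follows that, conditionally on $Y_0$, both $(z,\chi/(1+\eps))$ and $(z,1_O\Xi_\alpha)$ are $N$-probes at $Y_0$ of class $(n,m_{j+1}+1,3)$. This class does not depend on $N$. Since $\E H_n(Y_0)\leq\min\{\Lambda,H_*+\kappa\}$, dominated convergence gives, as $N\to\infty$,
\begin{equation}\label{above}
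\E\chi(z)\leq H_*+\kappa+\eps\Lambda+o(1),\qquad\E\,1_O\Xi_\alpha(z)\leq\Lambda+o(1).
\end{equation}

On the other hand, $\E\Psi(z)=\E\Psi(Y)$. By (F1), and because $\Gamma$ is good,
\[
\E\,1_O\ph(z)\geq\delta/2-nM_n\sqrt\eps .
\]
Conditioning on $\alpha$ and on everything before the fan, (F3) and \eqref{480} give $\E\,1_O\Theta_\alpha(z)\leq\delta/10$. Therefore
\[
\E\,1_O\Psi^\alpha(z)\leq\delta/10+2\sqrt\eps\,\Lambda+o(1).
\]
Combining these estimates with \eqref{value}, \eqref{above}, and \eqref{eps}, and letting $N\to\infty$, we get
\[
\delta/2\leq2\kappa+\delta/10+\delta/10+\sqrt\eps\,(3\Lambda+nM_n)\leq2\delta/5,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The RNP fails by Proposition \ref{tree}. By Proposition \ref{finite}, we may start from a random point $Z_1$ with $\E H_n(Z_1)<\infty$ for all $n$.

List all the data consisting of $n$, a rational $\delta>0$, an integer $\Lambda$, an $\eps(n,\delta,\Lambda)$-frame, and $N_0$, with each item occurring infinitely often. At stage $k$, take the $k$th item and put
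\[
O_k=\{H_n(Z_k)\leq\Lambda,\ s(Z_k)>3/4\}.
\]
If $\PP(O_k)>0$, apply Proposition \ref{escape} conditionally on $O_k$, with $D=k$ and $\rho=2^{-k}$. Leave $Z_k$ unchanged elsewhere. This gives a dilation $Z_{k+1}$ with $\E s(Z_{k+1})\leq\E s(Z_k)-\PP(O_k)/4$. The martingale $(Z_k)$ converges to a dilation $Z$.

Fix one item. Along its stages $\sum\PP(O_k)<\infty$, so almost surely only finitely many of these $O_k$ occur. Also, $s(Z_k)$ dominates the conditional probability of $\{Z\in\Sigma\}$ at time $k$. Hence $s(Z_k)\to1$ almost surely on this event. It follows that
\[
\PP\bigl(Z\in\Sigma,\ \sup\nolimits_kH_n(Z_k)\leq\Lambda\bigr)=0 .
\]
For every $n$, the nonnegative supermartingale $(H_n(Z_k))_k$ is almost surely bounded. By Proposition \ref{cover}, $Z$ is almost surely not divergent.

We finish with Edgar's argument. Choose a universally measurable $u:C\to X$ with $x\pm u(x)\in C$, and with $u(x)=0$ exactly when $x$ is extreme. Take independent random signs $(r_\xi)_{\xi<\omega_1}$. Put $f_0=Z$ and $f_{\xi+1}=f_\xi+r_\xi u(f_\xi)$.

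At a countable limit ordinal $\xi$, choose $0=\xi_0<\xi_1<\cdots$ tending to $\xi$. For almost every $x$, the conditional law of $(f_{\xi_k})$ given $Z=x$ is that of a martingale starting at a point which is not divergent. So this sequence $\tau$-converges almost surely, and we let $f_\xi$ be its limit. Each $f_\xi$ is a dilation of the earlier ones.

The function $Q(x)=\sum_\beta4^{-|\beta|}x(\beta)^2$ is convex and bounded on $C$. Thus $\E Q(f_\xi)$ is nondecreasing in $\xi$, and
\[
\E Q(f_{\xi+1})=\E Q(f_\xi)+\E Q(u(f_\xi)).
\]
There is no strictly increasing $\omega_1$-sequence of real numbers. Hence, for some $\xi$, we have $u(f_\xi)=0$ almost surely, that is, $f_\xi\in\Ext(C)$ almost surely. If the initial random point is a constant $x$, the law of $f_\xi$ is the required representing measure.
\end{proof}

We return to the questions of the introduction. Optimal integral representations and density of norm-attaining operators turn out to have different isomorphic content.

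\begin{corollary}
Let $B$ be the unit ball of an equivalent norm $|\cdot|$ on $X$. Every $x\in X$ can be written as $x=\int z\,d\mu(z)$, where $\mu$ is a positive measure of mass $|x|$ carried by $\Ext(B)$. Nevertheless, for some equivalent norm on $X$ and some Banach space $Y$, the norm-attaining operators are not dense in $\mathcal L(X,Y)$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to $B$. The second assertion holds in every space without the RNP \cite{B,H}.
\end{proof}

Tensoring destroys the property. The next proof follows the idea of Schachermayer \cite{S1} of recording all the restrictions of a measure.

\begin{proposition}
If $Y$ is infinite dimensional, then $X\pten Y$ contains a nonempty closed bounded convex set without extreme points.
\end{proposition}

\begin{proof}
Take a biorthogonal system $(y_\beta,y_\beta^*)_{\beta\in\T}$ in $Y$ with $\|y_\beta\|\leq4^{-|\beta|}$. Let $\mathcal P$ be the convex set of probabilities $\mu$ on $\Delta$ such that $x_{\mu|[\beta]}\in X$ for all $\beta$. It contains the uniform probability. The affine map $J\mu=\sum_\beta x_{\mu|[\beta]}\otimes y_\beta$ is bounded and injective on $\mathcal P$.

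Suppose that $(J\mu_k)$ converges, and pass to a subsequence with weak$^*$ limit $\mu$. Applying $\mathrm{Id}\otimes y_\beta^*$ shows that $x_{\mu_k|[\beta]}\to x_{\mu|[\beta]}$ in $X$. So $\mu\in\mathcal P$ and $J\mu_k\to J\mu$. Hence $J(\mathcal P)$ is closed.

No point mass belongs to $\mathcal P$, because its coefficients do not tend to $0$. So each $\mu\in\mathcal P$ has $0<\mu[\beta]<1$ for some $\beta$. It is then a proper convex combination of its conditional measures on $[\beta]$ and on the complement, both of which belong to $\mathcal P$.
\end{proof}

In particular, $\mathcal N(c_0,X)=\ell_1\pten X$ fails the KMP. Yet both factors have the integral representation property, and every element of this space attains its nuclear norm by \cite{DJRR}.

\section{Open Questions}

Our martingales never leave the smallest closed face containing their starting point, so they give no information about exposing functionals.

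\begin{question}
If every nonempty closed bounded convex subset of a Banach space has an exposed point, must the space have the RNP?
\end{question}

The last proposition leaves open the case of finite dimensional factors.

\begin{question}
Does $X\pten Y$ have the integral representation property whenever $Y$ is finite dimensional?
\end{question}

\end{document}
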